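\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\vphi}{\varphi}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\dlog}{\mathrm{d}\!\log}
\newcommand{\udS}{\underline{S}}
\newcommand{\rf}{\mathrm{ref}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
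\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Modular heights and finiteness in the cscK problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Odaka's modular height has the Northcott property on polarized manifolds with constant scalar curvature K\"ahler metrics, with no restriction on their automorphisms. This extends Faltings' finiteness theorem from abelian varieties to a class that contains all Calabi-Yau, canonically polarized and K\"ahler-Einstein Fano manifolds. More precisely, we bound the modular height from below by a positive multiple of a Weil height of the moduli point. The main tool is a quantitative form, valid at complex and $p$-adic places, of Chi Li's principle that an entropy bound forces algebraic approximability.
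\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $(X,L)$ be an $n$-dimensional polarized manifold over $\Qb\subset\bC$. Set $V=L^n$ and $\udS=-nK_X\cdot L^{n-1}/V$. When $X$ is an abelian variety, Faltings \cite{Fal83} attached to it a height that requires no projective embedding. He proved that a bound on this height leaves only finitely many polarized abelian varieties of given dimension and degree over a given number field. This finiteness is one of the main steps in his proof of the Mordell conjecture.

Odaka \cite{Oda18} extended the height to arbitrary polarized varieties by making the Mabuchi energy into an arithmetic intersection number. We recall his definition, in a normalization that is unchanged when $L$ is replaced by a multiple.

\begin{defn}\label{def-height}
A metrized model of $(X,L)$ consists of a number field $K$, a normal flat projective $\mcO_K$-scheme $\mcX$ with a relatively ample $\bQ$-line bundle $\mcL$ whose geometric generic fibre is $(X,L)$, and a smooth positively curved metric $\vphi$ on $\mcL$ at the complex places. Metrize $K_{\mcX/\mcO_K}$ by the volume form $V^{-1}(\ddc\vphi)^n$ and set
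\begin{equation}
h(\mcX,\mcL,\vphi)=\frac{1}{V[K:\bQ]}\left(\overline{K}_{\mcX/\mcO_K}\cdot\overline{\mcL}^{\,n}+\frac{\udS}{n+1}\overline{\mcL}^{\,n+1}\right).
\end{equation}
The modular height $h(X,L)\in\bR\cup\{-\infty\}$ is the infimum of these numbers over all metrized models.
\end{defn}

The canonical class is taken here as a Weil divisor class, so no $\bQ$-Gorenstein condition is imposed. For abelian varieties $h(X,L)$ is the Faltings height up to normalization \cite[\S2]{Oda18}. Odaka, and later Hattori-Odaka \cite{HO22}, showed for several classes of varieties that a model with suitable reductions and a constant scalar curvature K\"ahler (cscK) metric attains the infimum. These works leave open whether the modular height has the finiteness property for which Faltings introduced his height. Our first result says that it does. We call $(X,L)$ cscK if $c_1(L)$ contains a cscK metric on $X(\bC)$.

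\begin{thm}\label{thm-northcott}
Fix a polynomial $\chi$ and real numbers $d_0$ and $B_0$. Up to isomorphism over $\Qb$, there are only finitely many cscK polarized manifolds $(X,L)$ with Hilbert polynomial $\chi$ that can be defined over a number field of degree at most $d_0$ and satisfy $h(X,L)\le B_0$.
\end{thm}

We deduce this from a height inequality.

\begin{thm}\label{thm-height}
Let $(X_s,L_s)_{s\in S}$ be a smooth family of polarized manifolds over a quasi-projective $\Qb$-variety $S$, in which each isomorphism class occurs for only finitely many $s\in S(\bC)$. Let $h_S$ be a Weil height for an ample line bundle on a compactification of $S$. Then there are constants $c>0$ and $C$ such that
\begin{equation}\label{eq-main}
h(X_s,L_s)\ge c\cdot h_S(s)-C
\end{equation}
for every $s\in S(\Qb)$ for which $(X_s,L_s)$ is cscK.
\end{thm}

The cscK metric is assumed to exist at one complex place only. Nothing is assumed about automorphisms or about reductions modulo primes. By the theorems of Aubin and Yau and the boundedness of Fano manifolds, Theorem \ref{thm-northcott} has the following consequence.

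\begin{cor}\label{cor-KE}
In each of the following classes, there are only finitely many members of bounded modular height that can be defined over number fields of bounded degree:
\begin{enumerate}
\item polarized manifolds with $K_X\equiv0$ and given Hilbert polynomial;
\item canonically polarized manifolds with given Hilbert polynomial;
\item K\"ahler-Einstein Fano manifolds of given dimension, polarized by $-K_X$.
\end{enumerate}
\end{cor}

\begin{rem}
For a model with $\mcL=\pm K_{\mcX/\mcO_K}$ and the volume-normalized K\"ahler-Einstein metric, $h(\mcX,\mcL,\vphi)$ is $\pm\overline{\mcL}^{\,n+1}/((n+1)V[K:\bQ])$. In the Fano case this is, up to sign and normalization, the height for which Andreasson-Berman \cite{AB22} conjecture a sharp upper bound. Bost \cite{Bos96} and Zhang \cite{Zha96} proved lower bounds for the heights of Chow semistable varieties in a fixed projective space. The modular height is a limit of such heights as the embedding grows \cite{Oda18}, and bounds for each embedding do not give \eqref{eq-main} in the limit.
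\end{rem}

The modular height is a sum of local Mabuchi energies, one for each place. At a complex place the minimum of the Mabuchi energy is a potential for the Weil-Petersson form, and this is the source of positivity in \eqref{eq-main}. The problem is to carry this information to the other places, uniformly in $s$, although the local energy is minimized over an infinite-dimensional space.

Our starting point is Chi Li's proof that geodesic rays of finite Mabuchi slope are maximal \cite[Theorem 1.2, Lemma 3.1]{Li22}. He observed that the gap between a metric and its Demailly approximation is exponentially integrable, so that Jensen's inequality bounds the resulting loss of Monge-Amp\`ere energy by a small multiple of the entropy. We apply this argument to a single metric at an arbitrary place. It shows that a metric $\vphi$ lies below a Fubini-Study metric of level $\ell$ whose energy exceeds that of $\vphi$ by $O(1/\ell)$ times the entropy and the size of $\vphi$ (Theorem \ref{thm-approx}). Thus, up to a small error, all the local minimization problems become one finite-dimensional algebraic problem. The value of this problem is a Weil function on $S$ (Theorem \ref{thm-compare}). The Weil-Petersson form shows that the corresponding divisor is big, with a margin that exceeds the error.

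\begin{rem}
Several other ideas are borrowed. The finite-dimensional substitute for the entropy is modeled on the $\beta$-entropy of Darvas-Zhang \cite{DZ25}, and we follow them and Berman \cite{Ber19} in the use of an Aubin-Yau equation. Uniform approximation by multiplier ideals was used in families of Fano varieties by Blum-Liu \cite{BL22}. Energies of Fubini-Study metrics are expressed by resultants in \cite{Zha96,Pau12}, and Dervan \cite{Der25} used such expressions to show that the cscK condition is very general for finite automorphism groups. Our $p$-adic extension argument adapts the lifting of sections in \cite{BMP23}; that theory was applied to non-Archimedean metrics in \cite{FGK22}. The passage from a volume bound to a height inequality follows \cite{DGH21,YZ21}.

Our constants are not effective. We do not prove that the infimum in Definition \ref{def-height} is attained, which is the subject of Odaka's arithmetic Yau-Tian-Donaldson conjecture.
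\end{rem}

Section \ref{sec-pre} introduces the local functionals and a class of functions that can be compared across places. Section \ref{sec-approx} contains the approximation theorem, and section \ref{sec-entropy} gives algebraic lower bounds for the entropy. They are combined in section \ref{sec-compare}. Theorems \ref{thm-height} and \ref{thm-northcott} are proved in section \ref{sec-height}.

\section{Preliminaries}\label{sec-pre}

\subsection{Places and families}\label{sec-setup}

Let $F\subset\Qb$ be a number field. By a place $v$ we mean an embedding of $F$ in $\Omega_v=\bC$ or $\Qb_p$, with the usual absolute value. The norm $\|\cdot\|$ of a vector is the Euclidean norm over $\bC$ and the maximum norm over $\Qb_p$. We write $O_v(1)$ for a quantity bounded by a constant $c_v$, where $c_v=0$ for all but finitely many $v$. If $s$ is a point over a finite extension $K$ of $F$, then $\sum_v f_v(s)$ means $[K:\bQ]^{-1}\sum_\iota f_{\iota|F}(\iota(s))$, summed over all embeddings $\iota$ of $K$ in $\bC$ and in the fields $\Qb_p$. Such a sum of terms $O_v(1)$ is bounded independently of $K$.

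Until section \ref{sec-height} we fix a smooth, geometrically irreducible, closed subvariety $S\subset\mathbb{A}^m_F$, and set
\[
\lambda(s)=\log\max(1,|s_1|,\dots,|s_m|).
\]
We also fix a family $\mcU\subset\bP^N\times S$, smooth over $S$, whose fibres $X_s$ are geometrically connected of dimension $n\ge1$ and embedded by the complete linear system of $L=\mcO(1)$. Let $G_s\subset GL_{N+1}$ be the stabilizer of $X_s$. This is the automorphism group of $(X_s,L)$. We make two assumptions.
\begin{enumerate}
\item[(A1)] The Deligne pairings $\la L,\dots,L\ra$ and $\la K_{\mcU/S},L,\dots,L\ra$ are trivial on $S$. We fix trivializations.
\item[(A2)] For every $s$, the group $G_s$ acts by a character of finite order on the CM line, that is, on the fibre of $(n+1)V\la K_{\mcU/S},L,\dots,L\ra+V\udS\la L,\dots,L\ra$.
\end{enumerate}
The letter $C$ denotes constants that depend only on the family and the choices made in this subsection. The terms $O_v(1)$ may also depend on auxiliary parameters $\delta,\gamma,\ell$, but never on $s$ or on a metric. By the Nullstellensatz, a tuple $f$ of regular functions on $S$ without common zero satisfies
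\begin{equation}\label{eq-null}
\big|\log\|f\|\big|\le C_f\lambda+O_v(1).
\end{equation}

We write metrics additively, so that $|\sigma|_\vphi=|\sigma|e^{-\vphi}$ and $\ddc\log|z|=\delta_0$. A generating tuple $\tau$ of sections of a line bundle defines the semipositive metric $\log\|\tau\|$. Let $\psi=\log\|x\|$ be the metric on $L$ given by the coordinates. The bundle $B=K_{\mcU/S}+(n+1)L$ is generated by the Pl\"ucker coordinates of the Gauss map,
\[
\eta_{i_0\dots i_n}=x_{i_0}^{n+1}\,d(x_{i_1}/x_{i_0})\wedge\dots\wedge d(x_{i_n}/x_{i_0}).
\]
Let $\kappa=\log\|\eta\|$. We denote by $|\cdot|_\rf$ the norm of the metric $\kappa-(n+1)\psi$ on $K_{X_s}$. Over $\bC$ this metric is the one induced by $(\ddc\psi)^n$, up to a dimensional constant.

Choose an integer $a$ so large that $(a-1)L-B$ is generated by a tuple $\zeta$ of sections over $\mcU$, and that on every fibre the sections of $\ell L$ are given by forms of degree $\ell$ for all $\ell\ge a$. Define a semipositive metric $\theta$ on $L$ by
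\begin{equation}\label{eq-theta}
a\theta=\kappa+\psi+\log\|\zeta\|.
\end{equation}
The Nullstellensatz gives $|\theta-\psi|\le C\lambda+O_v(1)$.

For $\ell>a$, let $P_\ell\to S$ be the variety of $r$-tuples $\tau$ of forms of degree $\ell$ without common zero on $X_s$. Here $r$ is $N+1$ times the length of $\zeta$ times $\max_s h^0(K_{X_s}+(\ell-a+n+1)L)$. We call $\vphi_\tau=\ell^{-1}\log\|\tau\|$ a Fubini-Study metric of level $\ell$.

\subsection{Local functionals}

Fix a place $v$ and a point $s\in S(\Omega_v)$, and write $X=X_s$. Semipositive metrics are continuous psh metrics if $v$ is complex, and metrics given by nef $\bQ$-line bundles on models if $v$ is $p$-adic. In the latter case, measures and functions live on the Berkovich space of $X$. All mixed Monge-Amp\`ere measures are divided by $V$, so that $\mu_\vphi=(\ddc\vphi)^n$ is a probability measure when $\vphi$ is a metric on $L$.

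Metrics $\chi_0,\dots,\chi_n$ induce a metric on the Deligne pairing (see \cite{Zha96,BE21}). We denote by $(\chi_0\cdots\chi_n)$ the number $-V^{-1}\log$ of the norm of the trivializing section from (A1). Adding a function $f$ to $\chi_0$ changes this number by $\int f\,\ddc\chi_1\wedge\dots\wedge\ddc\chi_n$. For a semipositive metric $\vphi$ on $L$ define
\begin{align*}
\bfE(\vphi)&=\tfrac{1}{n+1}(\vphi^{n+1}), \qquad \bfR^\chi(\vphi)=(\chi\cdot\vphi^n),\\
\cJ(\vphi)&=\bfR^\kappa(\vphi)-(n+1)\bfR^\psi(\vphi)+\udS\,\bfE(\vphi),\\
\bfJ(\vphi)&=\textstyle\int(\vphi-\psi)\,d\mu_\psi-\bfE(\vphi)+\bfE(\psi),\\
(\bfI-\bfJ)(\vphi)&=\bfR^\psi(\vphi)-n\bfE(\vphi)-\bfE(\psi),\\
\bfJ_+(\vphi)&=\sup(\vphi-\theta)-\bfE(\vphi)+\bfE(\theta)\ \ge0,\\
\bfJ_G(\vphi)&=\inf\{\bfJ_+(g^*\vphi);\ g\in G_s(\Omega_v)\}.
\end{align*}
Except for $\bfE$ and $\bfR^\chi$, these do not change when a constant is added to $\vphi$.

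If $T$ is a product of $n-1$ semipositive curvature forms, then $-\int f\,\ddc f\wedge T\ge0$ for any difference $f$ of semipositive metrics. At $p$-adic places this is the local Hodge index theorem \cite[Theorem 2.1]{YZ17}. It has the usual consequences at all places: $\bfE$ is concave, $n^{-1}\bfJ\le\bfI-\bfJ\le n\bfJ$, and
\begin{equation}\label{eq-concave}
\bfE(\vphi')-\bfE(\vphi)\le\int(\vphi'-\vphi)\,d\mu_\vphi.
\end{equation}
When $\vphi\le\vphi'$, the right-hand side of \eqref{eq-concave} is at most $n+1$ times the left-hand side.

\begin{lem}\label{lem-energy}
Let $\vphi\le\vphi'$ be semipositive and set $\Delta=\bfE(\vphi')-\bfE(\vphi)$. Then
\begin{equation}\label{eq-Jmono}
\bfJ_+(\vphi)\le\bfJ_+(\vphi')+\Delta,\qquad \bfJ_G(\vphi)\le\bfJ_G(\vphi')+\Delta.
\end{equation}
For $\mathbf{F}\in\{\cJ,\bfI-\bfJ\}$ and any $\gamma\in(0,1)$ we have
\begin{equation}\label{eq-cont}
|\mathbf{F}(\vphi')-\mathbf{F}(\vphi)|\le\gamma\,\bfJ_+(\vphi')+C\gamma^{-1}\Delta.
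\end{equation}
\end{lem}
\begin{proof}
The first inequality in \eqref{eq-Jmono} is clear. It implies the second, because $\Delta$ is unchanged when both metrics are pulled back by $g$.

For \eqref{eq-cont} we may assume $\sup(\vphi'-\theta)=0$. Set $D=\bfE(\theta)-\bfE(\vphi)=\bfJ_+(\vphi')+\Delta$, $f=\vphi'-\vphi$ and $u=\theta-\vphi$. It suffices to bound $\int f\,\ddc\chi\wedge T$ by $C\sqrt{\Delta D}$, for $\chi\in\{\kappa,\psi\}$ and $T=(\ddc\vphi)^j\wedge(\ddc\vphi')^{n-1-j}$. Since $f\ge0$, \eqref{eq-theta} allows us to take $\chi=\theta$ instead. We have
\[
-\int f\,\ddc f\wedge T\le\int f\,\ddc\vphi\wedge T\le(n+1)\Delta.
\]
With $\bar\vphi=(\vphi+\vphi')/2$ we also have
\[
-\int u\,\ddc u\wedge T\le\int u\,\ddc\vphi\wedge T\le2^{n+1}\int(\theta-\bar\vphi)\,d\mu_{\bar\vphi}\le CD.
\]
Now write $\ddc\theta=\ddc\vphi+\ddc u$ and use the Cauchy-Schwarz inequality.
\end{proof}

We turn to the entropy. At a complex place, a metric is {\it admissible} if it is smooth and positively curved. We then set
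\[
\bfH(\vphi)=\frac12\int\log\frac{\mu_\vphi}{\mu_\psi}\,d\mu_\vphi,\qquad \Lambda(u)=\frac12\log\int e^{2u}\,d\mu_\psi.
\]
Jensen's inequality gives, for every continuous function $u$,
\begin{equation}\label{eq-jensen}
\int u\,d\mu_\vphi\le\bfH(\vphi)+\Lambda(u).
\end{equation}

At a $p$-adic place, $\vphi$ is {\it admissible} if it is given by an ample $\bQ$-line bundle $\mcL$ on a normal model $\mcX$ with geometrically reduced special fibre, over the integers of a finite extension of $\bQ_p$. Then $\mu_\vphi$ is supported on the Shilov points $x_E$ of the components $E$ of the geometric special fibre. The model is smooth at the generic point of $E$, so its relative $n$-forms define a norm $|\cdot|_\mcX$ on $K_X$ at $x_E$. Set
\[
A(x_E)=\log\big(|\cdot|_\rf/|\cdot|_\mcX\big),\qquad \bfH(\vphi)=\int A\,d\mu_\vphi.
\]
If $|x_j|$ is the largest coordinate at $x_E$, the forms $d(x_i/x_j)$ are regular at the generic point of $E$. Hence $A\ge0$.

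In both cases $\bfH\ge0$, and the Mabuchi energy of an admissible metric is
\[
\bfM_v(s,\vphi)=\bfH(\vphi)+\cJ(\vphi).
\]
Up to a positive factor and an additive constant, this is $-\log$ of the norm of the trivializing section of the CM line, for a metric that depends only on $(X,L,\vphi)$. Therefore $\bfM_v(s,g^*\vphi)-\bfM_v(s,\vphi)$ is a fixed multiple of $\log|\epsilon_s(g)|$, where $\epsilon_s$ is the character in (A2). So $\bfM_v$ is $G_s(\Omega_v)$-invariant.

In Definition \ref{def-height} it is enough to consider models with geometrically reduced fibres. Indeed, by the reduced fibre theorem \cite{BLR95}, any model becomes one after a finite base change and normalization. This operation subtracts an effective vertical conductor from the canonical class, so it does not increase the height. For such a model of $X_s$, with $s\in S(\Qb)$, the metrics $\vphi_v$ are admissible. The local decomposition of arithmetic intersection numbers then reads
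\begin{equation}\label{eq-decomp}
h(\mcX,\mcL,\vphi)=\sum_v\bfM_v(s,\vphi_v)+c(n,V),
\end{equation}
where the constant depends only on $n$ and $V$.

\subsection{Tropical functions}

\begin{defn}
A tropical function on an $F$-variety $Y$ is given by a finite partition of $Y$ into locally closed subsets and, on each piece, either one of the constants $\pm\infty$ or a $\bQ$-linear combination of expressions $\log\max_i|f_i|$, where the $f_i$ are regular functions without common zero. It defines a function on $Y(\Omega_v)$ for every $v$. A collection of functions on the sets $Y(\Omega_v)$ that differs from one of these by $O_v(1)$ is also called tropical.
\end{defn}

Tropical functions are preserved by pull-back, maxima, minima, and $\bQ$-linear combinations whenever these are defined. The next result allows us to solve a finite-dimensional optimization problem at all places at once.

\begin{prop}\label{prop-elim}
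Let $Y\to Z$ be a morphism of $F$-varieties and let $\Theta$ be tropical on $Y$. Then $z\mapsto\sup\{\Theta(y);\ y\in Y_z(\Omega_v)\}$ is tropical on $Z$. The same holds for the infimum.
\end{prop}
\begin{proof}
By Noetherian induction we may assume that $Z$ is irreducible, and replace it by a dense open subset.

{\bf Step 1:} Consider the algebraically closed, nontrivially valued fields $U\supset F$ whose valuation is trivial on $F$. Their value groups $\Gamma$ may have any rank, and we write the valuation as $\log|\cdot|$. The theory of these fields eliminates quantifiers in the language with a sort for $\Gamma$ (Robinson's theorem; see \cite[Theorem 7.1]{HHM08}). In particular, definable subsets of $\Gamma$ are finite unions of points and intervals. So $\vartheta(z)=\sup\Theta(Y_z(U))$ exists in $\Gamma\cup\{\pm\infty\}$. It is compatible with coarsening the valuation, that is, with passing to the quotient of $\Gamma$ by a proper convex subgroup.

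Quantifier elimination gives, after shrinking $Z$, invertible functions $f_1,\dots,f_q$ on $Z$ and a complete rational simplicial fan in $\bR^q$ with the following properties, for all $U$ simultaneously. The image of ${\rm tr}=(\log|f_j|)_j$ is a union of relatively open cones of the fan. Over each of these cones, $\vartheta$ is $\pm\infty$ or a rational linear form in ${\rm tr}(z)$.

Let $\sigma$ be one of these cones. Take real points $x'\in\sigma$ and $x\in\bar\sigma$. The pair $(x,x')$ is a point of $\sigma$ with coordinates in the lexicographic group $\bR^2$. So it equals ${\rm tr}(z)$ for a point $z$ over a field with this value group. Coarsening to $\bR$ shows that $x$ is in the image of ${\rm tr}$, and that $\vartheta$ is given over $x$ by the same formula as over $\sigma$. (This is the continuity criterion of Hrushovski-Loeser \cite{HL16}.) Taking $x=0$, we see that $\vartheta$ is either a constant $\pm\infty$ or finite everywhere. In the finite case it is a continuous piecewise linear function on a subfan. It then extends to such a function on $\bR^q$, which is a difference of two maxima of rational linear forms. Thus there is a tropical function $\Theta'$ that equals $\vartheta$ on $Z(U)$ for every $U$.

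{\bf Step 2:} We show that $\Theta'$ agrees with the supremum over $\Omega_v$ up to $O_v(1)$. For $j\ge1$, let $c^j_v=j$ if $v$ is complex or has residue characteristic at most $j$, and let $c^j_v=0$ otherwise. If the claim fails, then for each $j$ there are a place $v_j$ and a point $z_j\in Z(\Omega_{v_j})$ at which the two functions differ by more than $c^j_{v_j}$. Let $U$ be a nonprincipal ultraproduct of the fields $\Omega_{v_j}$.

If $c^j_{v_j}=0$ for almost all $j$, give $U$ the ultraproduct valuation. Otherwise, divide the ultraproduct of the value groups by the convex subgroup of bounded elements; this gives a non-Archimedean valuation even if the $v_j$ are complex. In both cases $U$ is a field as in Step 1. By \L o\'s's theorem, $\vartheta$ and $\Theta'$ differ at the point $(z_j)_j\in Z(U)$. This is a contradiction.
\end{proof}

Taking $Z$ to be a point, we see that a tropical function that is bounded above at one complex place is at most $O_v(1)$ at every place.

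\begin{lem}\label{lem-res}
Any product $(\chi_0\cdots\chi_n)$, with each $\chi_i\in\{\vphi_\tau,\theta,\psi\}$ and possibly one factor equal to $\kappa$, is tropical on $P_\ell$. So are $\bfJ_+(\vphi_\tau)$ and $\bfJ_G(\vphi_\tau)$.
\end{lem}
\begin{proof}
This is the description of the Deligne metric by Chow forms \cite[\S1]{Zha96}. Up to scaling, $\chi_i=\log\|\tau^i\|$ for a generating tuple $\tau^i$. Let $u^i$ be vectors of variables. The symbol $\la u^0\cdot\tau^0,\dots,u^n\cdot\tau^n\ra$, divided by the trivializing section, is a polynomial ${\rm Res}(u)$. Its coefficients are regular functions on $P_\ell$ without common zero.

At a $p$-adic place, take $u$ integral and general modulo the maximal ideal. The sections $u^i\cdot\tau^i$ then have no common zero on a model, so the symbol has norm $1$. Hence $V(\chi_0\cdots\chi_n)$ is the logarithm of the Gauss norm of ${\rm Res}$. At a complex place it is, up to a constant, the average of $\log|{\rm Res}|$ over a product of unit spheres. This differs by a bounded amount from the logarithm of the largest coefficient.

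The statement about $\bfJ_+$ and $\bfJ_G$ follows from Proposition \ref{prop-elim}, since $g^*\vphi_\tau=\vphi_{\tau\circ g}$.
\end{proof}

Together with \eqref{eq-null}, this proof gives a rational constant $C_0>0$ such that $|\cJ(\psi)|$ and $|\cJ(\theta)|$ are at most $C_0\lambda+O_v(1)$. Comparing a semipositive metric with $\theta$ by Lemma \ref{lem-energy}, we get
\begin{equation}\label{eq-cJgrow}
|\cJ(\vphi)|\le C(\bfJ_+(\vphi)+\lambda)+O_v(1).
\end{equation}

\section{Algebraic approximation under an entropy bound}\label{sec-approx}

For $\ell>a$ set $k=\ell-a$ and $t=a/\ell$. For any metric $\vphi$ on $L$ write
\[
\hat\vphi=(1-t)\vphi+t\theta.
\]
The following theorem is the form of Li's argument that we need.

\begin{thm}\label{thm-approx}
For every place $v$, every $s\in S(\Omega_v)$ and every admissible $\vphi$ on $X_s$, there is a Fubini-Study metric $\vphi_\tau$ of level $\ell$ such that
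\begin{equation}\label{eq-approx}
\vphi_\tau\ge\hat\vphi,\qquad\int(\vphi_\tau-\hat\vphi)\,d\mu_\vphi\le\frac{\bfH(\vphi)}{\ell}+O_v(1).
\end{equation}
If $v$ is complex, then moreover $\Lambda(\ell(\vphi_\tau-\hat\vphi))\le O(1)$.
\end{thm}
\begin{proof}
We will find a basis $\sigma$ of $H^0(X,K_X+(k+n+1)L)$ for which the function $u=\log\|\sigma\|-k\vphi-\kappa$ has the following properties:
\begin{itemize}
\item if $v$ is complex, then $u\ge-O(1)$ and $\Lambda(u)\le O(1)$;
\item if $v$ is $p$-adic, then $u\ge0$, and $u\le A$ on the support of $\mu_\vphi$.
\end{itemize}
In the complex case we then rescale $\sigma$ so that $u\ge0$. Let $\tau$ be the tuple of all products $\sigma_ix_j\zeta_l$, padded with zeros. By \eqref{eq-theta} we have $\ell(\vphi_\tau-\hat\vphi)=u$. The theorem follows from \eqref{eq-jensen} in the complex case and from the definition of $\bfH$ in the $p$-adic case.

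{\bf Step 1:} Suppose that $v$ is complex. Let $\chi=k\vphi+(n+1)\psi$, and let $\sigma$ be an orthonormal basis for the norm $\int_X|\cdot|^2e^{-2\chi}$. Then $\int e^{2u}d\mu_\psi$ is a constant times the length of $\sigma$, which is bounded.

Fix $x\in X$. Choose orthonormal linear forms $h_1,\dots,h_n$ that vanish at $x$, cut $X$ transversally in a finite set $Y$, and satisfy $|dh_1\wedge\dots\wedge dh_n|\ge\frac12e^{\kappa-\psi}$ at $x$. Since $\ddc\chi\ge(n+1)\ddc\psi$, the Ohsawa-Takegoshi-Manivel theorem \cite[Theorem 4.1]{Dem00} applies to the section $(h_i)$ of $L^{\oplus n}$. It extends any prescribed values on $Y$ to a section $\sigma'$ with
\[
\int_X|\sigma'|^2e^{-2\chi}\le C_n\sum_{y\in Y}\frac{|\sigma'|^2e^{-2\chi}}{|dh_1\wedge\dots\wedge dh_n|^2e^{-2n\psi}}(y).
\]
Prescribe a value of modulus $e^{k\vphi+\kappa}$ at $x$ and the value $0$ elsewhere. This gives $u(x)\ge-O(1)$.

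{\bf Step 2:} Suppose that $v$ is $p$-adic, and let $\vphi$ come from $(\mcX,\mcL)$ over the integers $\mcO$ of a $p$-adic field $K$. We enlarge $K$ so that $\vphi-\psi$ takes values in $\log|K^\times|$ at the points $x_E$. Let $\mcW$ be the set of sections $\sigma'$ with
\[
|\sigma'|_\mcX\,e^{-k\vphi-(n+1)\psi}\le1\quad\text{at every }x_E.
\]
This is the module of sections of a line bundle on the smooth locus of $\mcX\to{\rm Spec}\,\mcO$, whose complement has codimension at least two. So $\mcW$ is a lattice, and its formation commutes with extensions of $K$. Let $\sigma$ be a basis of $\mcW$. By construction $u(x_E)\le A(x_E)$.

By density it remains to show that $u(x)\ge0$ for $x\in X(\Qb_p)$. We enlarge $K$ so that $x$ is rational and $(\vphi-\psi)(x)\in\log|K^\times|$. The metrics $\psi$ and $\kappa$ are invariant under $GL_{N+1}(\mcO)$. So we may assume that $x=[1:0:\dots:0]$ and that $|dh_1\wedge\dots\wedge dh_n|=e^\kappa$ at $x$, where $h_i=x_i$ and we trivialize $L$ by $x_0$.

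Let $Y$ be a normal projective model that dominates $\mcX$ and maps to $\bP^N_\mcO$. Let $H$ be the pull-back of $\mcO(1)$. The $\bQ$-line bundle $P=k\mcL+H$ is semiample. It equals $(k+1)H+Z$ for a vertical $\bQ$-Cartier divisor $Z$. Replace $Y$ by the normalized blow-up of $\mcO_Y(-\lceil Z\rceil)$. We then get a line bundle $Q$ on $Y$ such that $Q-P$ is an effective vertical divisor with coefficient zero along the strict transforms of the components of the special fibre of $\mcX$.

Set $Y_0=Y$ and $D_i=Y_{i-1}\cap\{h_i=0\}$, and let $Y_i$ be the reduced irreducible component of $D_i$ through $x$. Then $Y_i$ has dimension $d_i=n+1-i$ and is smooth at $x$, and $Y_n={\rm Spec}\,\mcO$. Choose absolute integral closures with compatible maps $Y_i^+\to Y_{i-1}^+$. The bundles $P_i=P+(n-i)H$ become line bundles on them. Write $\mathbb{H}^j=H^jR\Gamma_{\mathfrak m}R\Gamma$, where $\mathfrak m\subset\mcO$ is the maximal ideal. We use Bhatt's vanishing theorem \cite{Bha20}, in the form \cite[Corollary 3.7]{BMP23}:
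\begin{quote}
If $W$ is an integral proper $\mcO$-scheme and $M$ is a semiample and big line bundle on $W$, then $\mathbb{H}^j(W^+,-M)=0$ for $j<\dim W$.
\end{quote}
Let $D_i^+\subset Y_{i-1}^+$ be the zero scheme of $h_i$. We apply the theorem to a finite cover of $Y_{i-1}$ on which $P_i$ is a line bundle. It shows that the connecting map
\[
\partial:\mathbb{H}^{d_i}(D_i^+,-P_i)\longrightarrow\mathbb{H}^{d_{i-1}}(Y_{i-1}^+,-P_{i-1})
\]
is injective.

We construct $\mcO$-linear maps $\xi_i:\mathbb{H}^{d_i}(Y_i^+,-P_i)\to K/\mcO$ by descending induction. Choose an element $\sigma_n$ of the fibre of $(k+1)L$ at $x$ with $|\sigma_n|=e^{k\vphi+\psi}$. It trivializes $P$ on $Y_n^+={\rm Spec}\,\overline{\mcO}$, and so identifies $\mathbb{H}^1(Y_n^+,-P)$ with $\overline K/\overline{\mcO}$. Since $K/\mcO$ is an injective module, its identity map extends to $\overline K/\overline{\mcO}$. This defines $\xi_n$. Given $\xi_i$, compose it with the restriction from $D_i^+$ to $Y_i^+$, and extend the result along $\partial$. This defines $\xi_{i-1}$.

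Put $Q_i=Q+(n-i)H$ and pull $\xi_i$ back along $\mcO_{Y_i}(-Q_i)\to\mcO_{Y_i^+}(-P_i)$. By Grothendieck and Matlis duality, we obtain a section $\sigma^{(i)}$ of $\omega_{Y_i/\mcO}\otimes Q_i$, and $\sigma^{(n)}=\sigma_n$. The connecting map for $D_i\subset Y_{i-1}$ is dual to the residue map. Hence $\sigma^{(i)}$ is, near $x$ in the generic fibre, the residue of $\sigma^{(i-1)}/h_i$. It follows that
\[
\sigma^{(0)}(x)=\pm\,\sigma_n\,dh_1\wedge\dots\wedge dh_n,
\]
which has modulus $e^{k\vphi+\kappa}$. Finally $\sigma^{(0)}\in\mcW$, because $Q_0$ agrees with $k\mcL+(n+1)H$ at the generic points of the special fibre of $\mcX$. So $u(x)\ge0$.
\end{proof}

As a first application we control the supremum of a metric when $X_s$ degenerates.

\begin{lem}\label{lem-sup}
Let $\vphi'$ be either a semipositive metric at a complex place, or a Fubini-Study metric of level $\ell$ at any place. Then
\begin{equation}\label{eq-submean}
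\bfJ_+(\vphi')\le\bfJ(\vphi')+C\lambda+O_v(1).
\end{equation}
Moreover, there is a rational constant $C_1\ge1$ such that for every semipositive $\vphi\le\vphi'$,
\begin{equation}\label{eq-Jup}
\bfJ_+(\vphi')\le C_1\big(\bfJ_+(\vphi)+\bfE(\vphi')-\bfE(\vphi)+\lambda\big)+O_v(1).
\end{equation}
The constants $C$ and $C_1$ do not depend on $\ell$.
\end{lem}
\begin{proof}
Let $v$ be complex. Since $|\theta-\psi|\le C\lambda+O(1)$, we have to bound
\[
b(\vphi')=\sup(\vphi'-\theta)-\int(\vphi'-\theta)\,d\mu_\psi
\]
by $C\lambda+O(1)$. First consider the fixed level $a+1$. By Lemma \ref{lem-res} and Proposition \ref{prop-elim}, $\sup_\tau b(\vphi_\tau)$ is tropical on $S$. It is locally bounded on $S(\bC)$, by the Green function estimate in a compact family of K\"ahler manifolds. A locally bounded semialgebraic function on a closed semialgebraic set has polynomial growth. Therefore $\sup_\tau b(\vphi_\tau)\le C\lambda+O(1)$.

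For an admissible $\vphi'$, take $\vphi_\tau$ of level $a+1$ from Theorem \ref{thm-approx}. Then $\vphi_\tau\ge\hat\vphi'$, and $\int(\vphi_\tau-\hat\vphi')d\mu_\psi\le O(1)$ by Jensen's inequality. So $(1-t)b(\vphi')=b(\hat\vphi')\le b(\vphi_\tau)+O(1)$. Uniform approximation gives \eqref{eq-submean} for all semipositive metrics at $v$.

At level $\ell$, the function $\bfJ_+(\vphi_\tau)-\bfJ(\vphi_\tau)-C\lambda$ is tropical on $P_\ell$ (we take $C$ rational). We have just bounded it at a complex place, so it is at most $O_v(1)$ everywhere.

To prove \eqref{eq-Jup}, combine \eqref{eq-submean} with
\[
\bfJ(\vphi')\le n(\bfI-\bfJ)(\vphi'),\qquad(\bfI-\bfJ)(\vphi)\le n\bfJ(\vphi)\le n\bfJ_+(\vphi)+C\lambda+O_v(1),
\]
and with \eqref{eq-cont} for $\mathbf F=\bfI-\bfJ$ and $\gamma=1/(2n)$.
\end{proof}

\section{Algebraic lower bounds for the entropy}\label{sec-entropy}

The integral $\Lambda(u)$ in \eqref{eq-jensen} only makes sense at a complex place. For an algebraic family of test functions $u$, we now replace it by a tropical function.

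\begin{prop}\label{prop-flat}
Fix rational numbers $\beta>0$ and $\gamma\in(0,1)$, and a level $\ell$. For $q=(\tau,\tau')\in P_\ell\times_SP_\ell$ set $u_q=\beta(\vphi_{\tau'}-\hat\vphi_\tau)$. There is a real-valued tropical function $\Lambda^\flat$ on $P_\ell\times_SP_\ell$ with the following properties.
\begin{enumerate}
\item At complex places, $\Lambda^\flat(q)\le\Lambda(u_q)+O(1)$.
\item At every place and for every admissible $\vphi$,
\begin{equation}\label{eq-flat}
\int u_q\,d\mu_\vphi\le\frac{\bfH(\vphi)}{1-\gamma}+\Lambda^\flat(q)+O_v(1).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
By Noetherian induction it suffices to define $\Lambda^\flat$ on a dense open subset of any irreducible subvariety $Q$ of the parameter space. In this proof constants may depend on $Q,\beta,\gamma,\ell$, but not on $q$.

{\bf Step 1:} We construct $\Lambda^\flat$. Let $Y=\mcU\times_SQ$ and choose a nonzero rational relative $n$-form $\eta$ on $Y$. On a dense open set $Y^\circ$, the form $\eta$ is regular and nonvanishing, and $u_q-\log|\eta|_\rf$ is a $\bQ$-linear combination of functions $\log\|f\|$, where the entries of the tuples $f$ are invertible.

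We apply weak toroidalization \cite[Theorem 1.1]{ADK13} to a compactification of $Y^\circ\to Q$. It gives a birationally equivalent morphism $Y'\to Q'$ of smooth projective varieties, toroidal for simple normal crossing boundaries, such that the interior of $Y'$ is an open subset of $Y^\circ$. The entries of the tuples $f$ have their zeros and poles in the boundary. So does $\eta$, viewed as a rational section of the relative log canonical bundle $\omega^{\log}$.

The sheaf of logarithmic $1$-forms on $Y'$ is locally generated by forms $\dlog z$ with $z$ rational. So there are finitely many rational functions $z_i$ such that, near each point of $Y'$, one of the forms $\dlog z_I=\dlog z_{i_1}\wedge\dots\wedge\dlog z_{i_n}$ generates $\omega^{\log}$. Let $U$ be the open subset of the interior of $Y'$ where all the $z_i$ are invertible. Shrink $Q$ so that it is an open subset of $Q'$ and every fibre $U_q$ is nonempty. Define
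\begin{equation}\label{eq-defflat}
\Lambda^\flat(q)=\sup_{y\in U_q(\Omega_v)}\Big(u_q(y)-\log\max_I|\dlog z_I|_\rf(y)\Big).
\end{equation}
This is tropical by Proposition \ref{prop-elim}.

{\bf Step 2:} We prove the first statement, which also shows that $\Lambda^\flat$ is finite. Cover $Y'(\bC)$ by finitely many relatively compact charts adapted to the boundary. In each chart use logarithmic coordinates, namely $\log w_j$ for the equations $w_j$ of the boundary and $w_j$ for the other coordinates. Do the same on $Q'$.

A toroidal morphism is log smooth. So in these coordinates the map $Y'\to Q'$ has bounded derivatives and a uniformly surjective differential. Consequently the fibre through any interior point $y$ contains a ball of fixed radius around $y$, in logarithmic coordinates. On this ball a rational function with divisor in the boundary varies in modulus by a bounded factor, since it is a monomial times a unit. Let $\omega_0$ be a generator of $\omega^{\log}$ in the chart. Integrating over the ball, we get
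\[
\int e^{2u_q}d\mu_\psi\ge c\,\frac{e^{2u_q(y)}}{|\omega_0|^2_\rf(y)}
\]
with $c>0$ independent of $y$ and $q$. By compactness, $\max_I|\dlog z_I/\omega_0|$ is bounded below by a positive constant. The first statement follows.

{\bf Step 3:} Suppose that $v$ is $p$-adic. By density, the inequality
\[
u_q\le\Lambda^\flat(q)+\log\max_I|\dlog z_I|_\rf
\]
holds at each Shilov point $x_E$. The special fibre is reduced, so each $z_i$ is a constant times a unit at the generic point of $E$. Hence $|\dlog z_I|_\mcX\le1$, which means $\log|\dlog z_I|_\rf\le A(x_E)$. Integrating against $\mu_\vphi$ gives \eqref{eq-flat}.

{\bf Step 4:} Suppose that $v$ is complex, and set $u=u_q-\Lambda^\flat(q)$. By \eqref{eq-defflat},
\begin{equation}\label{eq-cert}
e^{2u}\mu_\psi\le C\sum_I|\dlog z_I|^2
\end{equation}
as measures on $U_q$. By \eqref{eq-jensen} it suffices to prove $\Lambda((1-\gamma)u)\le C$.

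Cut the fibre $X$ into boundedly many measurable pieces, according to the largest coordinate $x_j$ and the largest Pl\"ucker coordinate containing the index $j$. On each piece, $n$ of the ratios $x_i/x_j$ define a map $p$ to the unit polydisc, of degree at most $V$. Moreover $\mu_\psi$ is at most $C$ times the pull-back of Lebesgue measure there. Fix one piece.

Each $z=z_i$ is a nonzero quotient of forms of bounded degree. So it satisfies a nontrivial relation $\sum_ja_j(p)z^j=0$, where the number of terms and the degrees of the polynomials $a_j$ are bounded. For an integer $R\ge1$, let $X_R$ be the part of the piece where $|a_j(p)|\ge e^{-R}\|a_j\|$ for all the coefficients in all these relations. Here $\|a_j\|$ is the supremum on the polydisc. By the Remez inequality, the rest of the piece has $\mu_\psi$-measure at most $Ce^{-\alpha R}$, for some fixed $\alpha>0$.

At any point, two nonzero terms of each relation have comparable moduli. So on $X_R$ the function $\log|z|$ lies within $CR$ of one of the numbers $(\log\|a_j\|-\log\|a_l\|)/(l-j)$, of which there are boundedly many. Each map $z_I$ to $(\bC^*)^n$ either has vanishing Jacobian or has bounded degree. Thus \eqref{eq-cert} gives $\int_{X_R}e^{2u}d\mu_\psi\le CR^n$. By H\"older's inequality,
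\[
\int_{X_{R+1}\setminus X_R}e^{2(1-\gamma)u}d\mu_\psi\le CR^ne^{-\alpha\gamma R}.
\]
The integral over $X_1$ is bounded as well. Summing over $R$ and over the pieces finishes the proof.
\end{proof}

\section{Comparison of Mabuchi energies at different places}\label{sec-compare}

For $\delta\ge0$ and $s\in S(\Omega_v)$, set
\[
m^\delta_v(s)=\inf\big\{\bfM_v(s,\vphi)-\delta\,\bfJ_G(\vphi);\ \vphi\text{ admissible}\big\}\in\bR\cup\{-\infty\}.
\]

\begin{thm}\label{thm-compare}
There is $c_0>0$ with the following property. For every rational $\delta\in(0,1]$ there is a tropical function $\Theta_\delta\le C_0\lambda$ on $S$, possibly taking the value $-\infty$, such that
\begin{align}
\Theta_\delta&\ge m_v^\delta-2\delta\lambda-O(1)&&\text{at every complex place},\label{eq-lower}\\
m_v^{c_0\delta}&\ge\Theta_\delta-\delta\lambda-O_v(1)&&\text{at every place}.\label{eq-upper}
\end{align}
\end{thm}
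\begin{proof}
Let $\gamma>0$ be a rational number that is sufficiently small compared with $\delta$ and the constants $C$. Put $\beta=\gamma^{-3}$ and fix a level $\ell\ge\gamma^{-5}$. With $\Lambda^\flat$ from Proposition \ref{prop-flat}, define
\begin{align*}
\Phi(\tau,\tau')&=\beta\big(\bfE(\vphi_{\tau'})-\bfE(\hat\vphi_\tau)\big)-\Lambda^\flat(\tau,\tau'),\\
\Psi(\tau)&=(1+\gamma)\sup_{\tau'}\Phi(\tau,\tau')+\cJ(\vphi_\tau)-\frac{\delta}{C_1}\bfJ_G(\vphi_\tau)+C_2\gamma\,\bfJ_+(\vphi_\tau).
\end{align*}
The rational constant $C_2$ will be chosen in Step 1, independently of $\gamma$. By Lemma \ref{lem-res} and Proposition \ref{prop-elim}, there is a tropical function equal to $\inf_\tau\Psi$ up to $O_v(1)$. Let $\Theta_\delta$ be the minimum of this function and $C_0\lambda$.

We will use the following remark in both steps. If $\sup(\vphi-\theta)=0$, then
\begin{equation}\label{eq-hat}
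\vphi\le\hat\vphi,\qquad\bfE(\hat\vphi)-\bfE(\vphi)\le\int(\hat\vphi-\vphi)\,d\mu_\vphi\le(n+1)\,t\,\bfJ_+(\vphi).
\end{equation}

{\bf Step 1:} We prove \eqref{eq-lower}. At a complex place $\bfH(\psi)=0$, so $m_v^\delta\le C_0\lambda+O(1)$. It therefore suffices to bound $\Psi(\tau)$ from below for each $\tau$. By Proposition \ref{prop-flat}, we may replace $\Lambda^\flat$ by $\Lambda$ for this purpose. The resulting expression is unchanged by adding a constant to $\vphi=\vphi_\tau$, so we assume $\sup(\vphi-\theta)=0$.

Define $b$ by $1/\beta=1/b+1/\ell$. By the Aubin-Yau theorem there is an admissible metric $w$ with
\[
\mu_w=e^{2b(w-\vphi)}\mu_\psi.
\]
Set $\tilde w=\max(w,\vphi)$ and $\Delta=\bfE(\tilde w)-\bfE(\vphi)\ge0$. By \eqref{eq-concave},
\begin{align*}
\bfH(w)&=b\int(w-\vphi)\,d\mu_w\le b\big(\bfE(w)-\bfE(\vphi)\big)\le b\Delta,\\
\bfE(\tilde w)-\bfE(w)&\le\int(\vphi-w)_+\,e^{2b(w-\vphi)}d\mu_\psi\le1.
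\end{align*}
Apply \eqref{eq-cont} to the pairs $\vphi\le\tilde w$ and $w\le\tilde w$, and bound $\bfJ_+(\tilde w)$ by \eqref{eq-Jup}. This gives
\[
\cJ(w)\le\cJ(\vphi)+C\gamma(\bfJ_+(\vphi)+\lambda)+C\gamma^{-1}\Delta+O(1).
\]
Next apply \eqref{eq-Jup} to the pairs $g^*w\le g^*\tilde w$ and take the infimum over $g$. Together with \eqref{eq-Jmono}, this gives
\[
\bfJ_G(\vphi)\le\bfJ_G(\tilde w)+\Delta\le C_1(\bfJ_G(w)+\lambda)+\Delta+O(1).
\]
We insert these estimates in the inequality $\bfH(w)+\cJ(w)\ge m_v^\delta+\delta\bfJ_G(w)$ and get
\begin{equation}\label{eq-step1}
\Big(b+\frac C\gamma\Big)\Delta+\cJ(\vphi)\ge m_v^\delta+\frac{\delta}{C_1}\bfJ_G(\vphi)-\delta\lambda-C\gamma(\bfJ_+(\vphi)+\lambda)-O(1).
\end{equation}

Now let $\vphi_{\tau'}\ge\hat w$ be the approximation of $w$ from Theorem \ref{thm-approx}. We have $\Lambda(\ell(\vphi_{\tau'}-\hat w))\le O(1)$. We also have $\Lambda(b(\hat w-\hat\vphi))\le0$, since $\hat w-\hat\vphi=(1-t)(w-\vphi)$ and $\Lambda(b(w-\vphi))=0$. By H\"older's inequality,
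\[
\Lambda\big(\beta(\vphi_{\tau'}-\hat\vphi)\big)\le O(1).
\]
Because $\bfE$ is concave and $\bfE(\theta)\ge\bfE(\vphi)$,
\[
\bfE(\vphi_{\tau'})\ge(1-t)\bfE(w)+t\bfE(\theta)\ge\bfE(\vphi)+(1-t)(\Delta-1).
\]
Using \eqref{eq-hat} and $\beta t\le a\gamma^2$, we obtain
\[
\Phi(\tau,\tau')\ge(1-t)\beta\Delta-C\gamma^2\bfJ_+(\vphi)-O(1).
\]
Finally, $b\le\beta/(1-\gamma^2)$, so for small $\gamma$ we have
\[
(1+\gamma)(1-t)\beta-b\ge\tfrac12\gamma^{-2}\ge C\gamma^{-1}.
\]
Thus \eqref{eq-step1} shows that $\Psi(\tau)\ge m_v^\delta-2\delta\lambda-O(1)$, once $C_2$ is large and $C\gamma\le\delta$.

{\bf Step 2:} We prove \eqref{eq-upper}. Let $v$ be any place and let $\vphi$ be admissible. Both $\bfM_v$ and $\bfJ_G$ are invariant under $G_s$ and under translations. So we may assume that $\sup(\vphi-\theta)=0$ and $\bfJ_+(\vphi)\le2\bfJ_G(\vphi)+\varepsilon$, for an arbitrary $\varepsilon>0$ that we let tend to $0$ at the end. Abbreviate $\bfH=\bfH(\vphi)$ and $\bfJ_+=\bfJ_+(\vphi)$.

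Take $\vphi_\tau$ from Theorem \ref{thm-approx}. Then $\vphi_\tau\ge\vphi$ and $\hat\vphi_\tau\ge\vphi$. By \eqref{eq-approx}, \eqref{eq-hat} and \eqref{eq-concave}, each of the three quantities
\[
\int(\vphi_\tau-\vphi)\,d\mu_\vphi,\qquad\int(\hat\vphi_\tau-\vphi)\,d\mu_\vphi,\qquad\Delta=\bfE(\vphi_\tau)-\bfE(\vphi)
\]
is at most $C\gamma^5(\bfH+\bfJ_+)+O_v(1)$. Hence, for every $\tau'$,
\begin{align*}
\bfE(\vphi_{\tau'})-\bfE(\hat\vphi_\tau)&\le\bfE(\vphi_{\tau'})-\bfE(\vphi)\le\int(\vphi_{\tau'}-\vphi)\,d\mu_\vphi\\
&\le\int(\vphi_{\tau'}-\hat\vphi_\tau)\,d\mu_\vphi+C\gamma^5(\bfH+\bfJ_+)+O_v(1).
\end{align*}
Multiplying by $\beta$ and using \eqref{eq-flat}, we get
\[
\sup_{\tau'}\Phi(\tau,\tau')\le\frac{\bfH}{1-\gamma}+C\gamma^2(\bfH+\bfJ_+)+O_v(1).
\]
The other terms of $\Psi(\tau)$ are controlled by Lemmas \ref{lem-energy} and \ref{lem-sup}:
\begin{align*}
\bfJ_+(\vphi_\tau)&\le C_1(\bfJ_++\Delta+\lambda)+O_v(1),\\
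\cJ(\vphi_\tau)&\le\cJ(\vphi)+\gamma\bfJ_+(\vphi_\tau)+C\gamma^{-1}\Delta,\\
\bfJ_G(\vphi_\tau)&\ge\bfJ_G(\vphi)-\Delta.
\end{align*}
Since $\Theta_\delta\le\Psi(\tau)+O_v(1)$, we conclude that
\[
\Theta_\delta\le\bfM_v(s,\vphi)-\frac{\delta}{C_1}\bfJ_G(\vphi)+C\gamma(\bfH+\bfJ_++\lambda)+O_v(1).
\]
By \eqref{eq-cJgrow} we have $\bfH\le\bfM_v(s,\vphi)+C(\bfJ_++\lambda)+O_v(1)$. So for small $\gamma$,
\[
(1+C\gamma)\,\bfM_v(s,\vphi)\ge\Theta_\delta+\frac{\delta}{2C_1}\bfJ_G(\vphi)-C'\gamma(\lambda+\varepsilon)-O_v(1).
\]
Divide by $1+C\gamma$. Since $\Theta_\delta\le C_0\lambda$, this lowers the term $\Theta_\delta$ by at most $CC_0\gamma\lambda$. We obtain \eqref{eq-upper} with $c_0=1/(4C_1)$.
\end{proof}

\section{Height inequality and finiteness}\label{sec-height}

\subsection{The height inequality}

We use three results from K\"ahler geometry. Here $\bfM$ denotes the Mabuchi energy at the complex place given by $\Qb\subset\bC$.

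\begin{enumerate}
\item[(K1)] A cscK metric minimizes $\bfM$ \cite{BB17}. A fibre is cscK if and only if $\bfM\ge\delta\bfJ_G-C$ on that fibre for some $\delta>0$ and $C$. This is \cite[Theorem 1.5]{BDL20} and \cite{CC21}; see \cite{BJ25} for the formulation with ${\rm Aut}(X,L)$. On a fixed fibre $\bfJ_+-\bfJ$ is bounded, so either functional can be used.

\item[(K2)] If $\dim G_s$ is constant and (A2) holds, then a cscK metric on one fibre extends to a smooth family of cscK metrics on the nearby fibres \cite{FS90,RST13}. Indeed, the identity components of the $G_s$ form a smooth group scheme with a reductive fibre, which is therefore locally constant. So a maximal compact subgroup acts on the nearby fibres. The equivariant implicit function theorem gives extremal metrics, and these are cscK because the Futaki invariant vanishes by (A2).

\item[(K3)] Let $\vphi_s$ be a smooth family of cscK metrics. For a $(1,0)$-vector $\xi$ tangent to $S$, let $\tilde\xi$ be its lift orthogonal to the fibres for the curvature of $\vphi$ on the total space. The function $s\mapsto\bfM(s,\vphi_s)$ has complex Hessian in the direction $\xi$ equal to a positive constant times $\int_{X_s}|\bar\partial\tilde\xi|^2d\mu_{\vphi_s}$. This is the fibre integral formula for the Weil-Petersson form \cite[\S7]{FS90}.
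\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm-height}]
Let $\Sigma\subset S(\Qb)$ be the set of cscK points. By Noetherian induction we may assume that $S$ is irreducible and $\Sigma$ is Zariski dense, and it is enough to prove \eqref{eq-main} on a dense open subset.

Replace $L$ by a multiple. This does not change the modular height, and each isomorphism class still occurs finitely often. After shrinking $S$, we are in the setting of section \ref{sec-setup} over some number field $F$, with (A1) and with $\dim G_s$ constant. For $s\in\Sigma$ the Mabuchi energy is bounded below, so $|\epsilon_s|=1$ on $G_s(\bC)$ and $\epsilon_s$ has finite order. This condition on $s$ is constructible. So after shrinking $S$ again we have (A2). On $S$ we have $h_S\le C\sum_v\lambda+C$, so it suffices to prove \eqref{eq-main} with $\sum_v\lambda$ in place of $h_S$.

We write $m^\delta$ for $m_v^\delta$ at the given complex place.

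{\bf Step 1:} We bound $m^\delta$ from below on a Zariski open set. By (K2), the cscK locus contains a nonempty Euclidean open subset of $S(\bC)$. It therefore contains a point $s_0$ that is generic over $F$. By (K1), $m^{\delta_0}(s_0)>-\infty$ for some rational $\delta_0\in(0,1]$. By \eqref{eq-lower}, $\Theta_{\delta_0}$ is finite at $s_0$. As $s_0$ is generic, there is a dense affine open set on which $\Theta_{\delta_0}$ is a single linear combination of functions $\log\max|f_i|$.

Replace $S$ by this open set, and change $\lambda$ accordingly. By \eqref{eq-upper} and \eqref{eq-null}, with $\delta_1=c_0\delta_0$ we have
\begin{equation}\label{eq-coercive}
m_v^{\delta_1}\ge-C\lambda-O_v(1)\quad\text{at every place}.
\end{equation}
If $S$ is a point, the theorem follows from \eqref{eq-decomp}. From now on $d=\dim S\ge1$. The variety $S$ is now fixed, and the constants $C$ and $C_0$ refer to it.

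{\bf Step 2:} By \eqref{eq-coercive} and (K1), every complex fibre is cscK. By (K1)--(K3), the function $m^0$ is smooth and psh on $S(\bC)$. We claim that
\begin{equation}\label{eq-WP}
\int_{S(\bC)}(\ddc m^0)^d>0.
\end{equation}
Suppose not. Then $\ddc m^0$ is degenerate everywhere. On the open set where its rank is maximal, its kernel defines a foliation with complex leaves of positive dimension. Take a holomorphic disc in a leaf. Over this disc $\bar\partial\tilde\xi=0$ along the fibres, by (K3). So the flow of the horizontal lifts identifies the fibres as complex manifolds. Parallel transport for the Chern connection lifts these identifications holomorphically to $L$, because the curvature vanishes on a pair consisting of a horizontal and a vertical vector. Thus infinitely many fibres are isomorphic, contrary to our assumption. This proves \eqref{eq-WP}. Fix a number $v_0>0$ smaller than the integral.

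The function $\delta\mapsto m^\delta(s)$ is concave, being an infimum of affine functions. Since $m^0\le C_0\lambda+O(1)$, the bound \eqref{eq-coercive} gives $m^\delta\ge m^0-C\delta\lambda-O(1)$ for $\delta\le\delta_1$. So by \eqref{eq-lower} there is a rational constant $C_3$, independent of $\delta$, such that
\begin{equation}\label{eq-sandwich}
m^0\le\Theta_\delta+C_3\delta\lambda+O(1)\quad\text{on }S(\bC).
\end{equation}

{\bf Step 3:} Fix a small rational $\delta$. On a dense open subset $S_\delta$ we can write $\Theta_\delta=\sum_jc_j\log\max_i|f_{ji}|$. Choose a smooth projective variety $\bar S\supset S_\delta$ on which the tuples $f_j$ and $(1,s_1,\dots,s_m)$ define morphisms to projective spaces. Then $\Theta_\delta$ and $\lambda$ are Weil functions of a $\bQ$-divisor $D$ and a nef divisor $H$ on $\bar S$. In particular,
\[
\sum_v\Theta_\delta=h_D+O(1),\qquad\sum_v\lambda=h_H+O(1)\qquad\text{on }S_\delta(\Qb).
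\]
The number $H^d$ is the degree of $S\subset\mathbb A^m$, so it is independent of $\delta$.

Set $D'=D+C_3\delta H$. Since $\Theta_\delta\le C_0\lambda$, we have $D'\le C_4H$ with $C_4=C_0+C_3$. By \eqref{eq-sandwich}, $m^0$ defines a psh metric on $D'$ over $S_\delta(\bC)$ whose local potentials are bounded above near the boundary. It therefore extends to a psh metric over $\bar S(\bC)$. Boucksom's theorem \cite[Theorem 1.2]{Bou02} says that the volume of a line bundle is at least $\int T_{ac}^d$ for every closed positive current $T$ in its class. Hence ${\rm vol}(D')>v_0$.

By Fujita approximation, on a higher model $D'$ is the sum of an effective $\bQ$-divisor and a nef $\bQ$-divisor $P$ with $P^d>v_0$. As $C_4H-P$ is pseudoeffective, $P^{d-1}\cdot H\le C_4^{d-1}H^d$. Fix a rational number $c$ with
\[
0<c<\frac{v_0}{d\,C_4^{d-1}H^d}.
\]
This choice is independent of $\delta$. We have $P^d>d\,c\,P^{d-1}\cdot H$, so $P-cH$ is big by Siu's criterion \cite[Theorem 2.2.15]{Laz04}. Thus $D-(c-C_3\delta)H$ is big. It follows that
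\begin{equation}\label{eq-big}
h_D\ge(c-C_3\delta)h_H-O(1)
\end{equation}
on the $\Qb$-points of a dense open subset of $S_\delta$.

{\bf Step 4:} Let $s$ be such a point, and let $(\mcX,\mcL,\vphi)$ be a metrized model of $X_s$ with geometrically reduced fibres. By \eqref{eq-decomp}, \eqref{eq-upper} and \eqref{eq-big},
\begin{align*}
h(\mcX,\mcL,\vphi)&\ge\sum_vm_v^{c_0\delta}(s)-O(1)\\
&\ge h_D(s)-\delta h_H(s)-O(1)\\
&\ge\big(c-(C_3+1)\delta\big)h_H(s)-O(1).
\end{align*}
Choose $\delta$ so that $(C_3+1)\delta\le c/2$, and take the infimum over all models.
\end{proof}

\subsection{The Northcott property}

\begin{proof}[Proof of Theorem \ref{thm-northcott}]
By Matsusaka's big theorem, there is an integer $l$ depending only on $\chi$ such that $lL$ is very ample and has no higher cohomology. The isomorphism class of $(X,lL)$ determines that of $(X,L)$ up to finitely many choices, since the $l$-torsion of ${\rm Pic}(X)$ is finite. So we may replace $L$ by $lL$. The isomorphism classes in question are then $PGL_{N+1}$-orbits in the locus $\mathcal H$ of the Hilbert scheme that parametrizes smooth connected varieties embedded by complete linear systems.

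By Rosenlicht's theorem and Noetherian induction, $\mathcal H$ is a finite union of invariant locally closed subsets $\mathcal H_j$ with geometric quotients $\mathcal H_j\to M_j$. After refining this partition, there are locally closed subsets $S_j\subset\mathcal H_j$ that are finite and surjective over $M_j$. All these data are defined over one number field. The family over each $S_j$ satisfies the assumption of Theorem \ref{thm-height}.

If $(X,L)$ is defined over a field of degree at most $d_0$, then it gives a point of bounded degree on some $M_j$. So it is isomorphic to the fibre over a point $s\in S_j(\Qb)$ of bounded degree. If moreover $(X,L)$ is cscK and $h(X,L)\le B_0$, then Theorem \ref{thm-height} bounds the Weil height of $s$. By Northcott's theorem there are only finitely many such points.
\end{proof}

\end{document}
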